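\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
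\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Ranks over $\Zp$-extensions of arbitrary number fields]{Ranks of supersingular elliptic curves over $\Zp$-extensions of arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve with good supersingular reduction at $p\ge5$, and let $F$ be any number field in which $p$ is unramified. We prove that the Mordell--Weil group of $E$ is finitely generated over every $\Zp$-extension of $F$ that satisfies an explicit local condition, independent of $E$. If $F$ is totally complex and $p$ is inert, the condition holds outside finitely many proper linear subspaces, and the rank over the $n$th layer of the maximal $\Zp^d$-extension of $F$ is $O(p^{(d-1)n})$.
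\end{abstract}

\maketitle

\section{Introduction}
An elliptic curve has finite rank over each layer of a $\Zp$-extension, but these ranks may tend to infinity. The resulting question goes back to Mazur \cite{Ma72}: {\it Along which $\Zp$-extensions of a number field $F$ does the rank stay bounded?}

For curves defined over $\Q$, the theorems of Kato \cite{Ka} and Rohrlich \cite{Ro84} give boundedness along the cyclotomic extension of an abelian field. Over an imaginary quadratic field, Heegner points can make the rank grow along the anticyclotomic extension \cite{Co,Va}. Mazur's Growth Number Conjecture \cite{Ma84}, which Lei and Sprung \cite{LS} extended to supersingular primes, predicts that it grows along no other. For split $p$, they bound the rank by $O(p^n)$ in the $\Zp^2$-extension, under a cotorsion hypothesis if $p\mid a_p\ne0$. Later work limits the number of exceptional $\Zp$-extensions and verifies the conjecture in cases of small rank \cite{GHKL,KMS,KL,Lim1}. For curves with complex multiplication by the base field, see \cite{Ro88}. Over general number fields, the available estimates \cite{DR,HL,IP,Lim1} start from the assumption that a Selmer group is finite or cotorsion, and there is no Euler system to supply it.

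In this article we obtain unconditional results over arbitrary number fields, in any rank. Let $p$ be unramified in $F$, and let $F_\infty/F$ be the $\Zp$-extension cut out by $\lambda:G_F\twoheadrightarrow\Zp$. For $\p\mid p$, class field theory writes $\lambda$ on the units of $F_\p$ as $u\mapsto\Tr_{F_\p/\Qp}(c_\p\log u)$. We call $c_\p\in F_\p$ the \emph{slope} at $\p$, and put
\[
e_\p=\sum_{j\ge0}p^j\sigma^j(c_\p),
\]
where $\sigma$ is the arithmetic Frobenius of $F_\p$. The \emph{exponents} of $F_\infty$ are the $[F:\Q]$ numbers $\tau(e_\p)$, indexed by the primes $\p\mid p$ and the embeddings $\tau:F_\p\to\overline{\Q}_p$. Consider the following condition.

\medskip
\begin{itemize}
\item[\textbf{(H.gen)}] One of the exponents is not in $\Qp$, and is not a $\Qp$-multiple of any of the other $[F:\Q]-1$ exponents.
\end{itemize}
\medskip

\begin{theorem}\label{thm:main}
Let $E/\Q$ be an elliptic curve with good supersingular reduction at $p\ge5$, and let $F$ be a number field in which $p$ is unramified. Then $E(F_\infty)$ is finitely generated for every $\Zp$-extension $F_\infty/F$ satisfying \textup{\textbf{(H.gen)}}.
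\end{theorem}

If $p$ is inert in $F\neq\Q$ and $c$ is the slope, the condition says that $c^{p-1}$ generates the completion $F_p$ over $\Qp$. This leads to the following statements.

\begin{corollary}\label{cor:main}
Let $E$ and $p$ be as above, and suppose that $p$ is inert in $F$. Then $E(F_\infty)$ is finitely generated in each of the following cases.
\begin{enumerate}[\upshape(a)]
\item $F$ is totally complex, and $\lambda$ avoids a certain finite union of proper linear subspaces of $\Hom(G_F,\Qp)$ which depends only on $F$ and $p$.
\item $[F:\Q]$ is an odd prime, and $F_\infty$ is not cyclotomic.
\item $F$ is an imaginary cyclic field of $2$-power degree, and $F_\infty$ is not anticyclotomic, i.e.\ complex conjugation does not send $\lambda$ to $-\lambda$.
\end{enumerate}
\end{corollary}

For example, $X_0(11)$ has finite rank over every non-cyclotomic $\Z_{19}$-extension of $\Q(\sqrt[3]{2})$. Part (b) places no restriction on the Galois closure of $F$. Part (c) says that over fields such as $\Q(\zeta_5)$ and $\Q(\zeta_{17})$, growth is confined to the anticyclotomic directions. We also obtain the analogue of the estimate of Lei and Sprung in all dimensions.

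\begin{theorem}\label{thm:multi}
Let $E$ and $p$ be as above, with $p$ inert in $F$. Let $\widetilde F/F$ be a $\Zp^d$-extension containing at least one $\Zp$-extension that satisfies \textup{\textbf{(H.gen)}}, and let $\widetilde F_n$ be its layer with group $(\Z/p^n\Z)^d$. Then
\[
\rank E(\widetilde F_n)=O(p^{(d-1)n}).
\]
In particular, this holds if $F$ is totally complex and $\widetilde F$ is the compositum of all its $\Zp$-extensions.
\end{theorem}

As in \cite{LS}, we work one character $\chi$ at a time and compare two subspaces of the local cohomology at $p$: the image $\cG$ of global Iwasawa cohomology, and the Kummer image. Over a general field we know nothing about the position of $\cG$. All we use is that it is defined over the Iwasawa algebra, so that it varies analytically over the whole open unit disc of characters. We show that the Kummer images admit no such description.

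More precisely, outside a compact subset of the disc we split the local cohomology into analytic lines, each carrying a sign. At a character of large finite order, the Kummer image is the sum of the lines of one sign. Signed decompositions over the Iwasawa algebra itself are known in towers of cyclotomic or anticyclotomic type and over $\Qp$ \cite{Ru,Ko,IP,Kim,BKO,BKNO}. Under \textbf{(H.gen)} the picture is different. The projectors onto our lines have infinitely many poles, which accumulate at one another and whose residues decay exponentially. It follows that one line can be moved freely without violating any linear dependence with $\cG$. A point of infinite order in the $\chi$-part of the Mordell--Weil group forbids such a motion, since all its local components are non-zero.

Several ingredients have antecedents. The Fargues--Fontaine curve was applied to Bloch--Kato groups in infinite extensions by Ponsinet \cite{Po}. Our first estimates are of the kind introduced by Tate, Sen and Cherbonnier--Colmez \cite{Ta,Sen,CC}. The poles come from small divisors, as in the complex Borel series studied by Marmi and Sauzin \cite{MS}. The non-triviality of the localization of a point is also used in \cite{Lim2} to bound fine Mordell--Weil groups.

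\textbf{Outlook.} Our method says nothing when $p$ is ordinary, when $p$ splits completely in $F$, or when $F_\infty$ is cyclotomic. In particular it does not settle the Growth Number Conjecture in its original, ordinary, form. If growth always comes from root numbers (cf.\ \cite{MR}), the answer to the following question should be positive.

\begin{question}
Suppose that an elliptic curve $E/\Q$ has infinite rank over $F_\infty$. Is there an automorphism of the Galois closure $F'$ of $F$ that sends $\lambda|_{G_{F'}}$ to its negative?
\end{question}

\section{Setup and notation}
We fix $E$ and $p$ as in Theorem~\ref{thm:main}, so that $a_p=0$. Let $T=T_pE$ and $V=T[1/p]$, and normalize $\ord p=1$. Sections 2--4 are local.

\subsection{Characters}
Let $L/\Qp$ be unramified of degree $f$, with Frobenius $\sigma$ and residue field $\mathbf F_q$. Let $\kappa:G_L\to\cO_L^\times$ be the Lubin--Tate character for the uniformizer $p$. Fix a ramified continuous homomorphism $\lambda:G_L\to\Zp$. On inertia it equals $\Tr(c\log\kappa)$, where $c$ is its slope (up to a sign that plays no role). Write $c=p^{s-1}c_0$ with $c_0\in\cO_L^\times$ and $s\ge0$, and put
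\[
\lambda_0=p^{-1}\Tr(c_0\log\kappa),\qquad e_0=\sum_{j\ge0}p^j\sigma^j(c_0)\in\cO_L^\times,\qquad e=p^{s-1}e_0.
\]
Then $\lambda-p^s\lambda_0$ is unramified, and $\lambda_0$ cuts out a totally ramified $\Zp$-extension $L_\infty/L$. Let $H=G_{L_\infty}$, and let $\gamma\in G_L/H$ satisfy $\lambda_0(\gamma)=1$. With $\Lambda=\Zp[[X]]$, set
\[
\delta=(1+X)^\lambda,\qquad S=(1+X)^{-p^s}-1,\qquad N=\gamma-1,\qquad\partial=N-S.
\]

Let $\cK$ be a sufficiently large finite extension of $\Qp$, and let $\tau$ run over the $f$ embeddings $L\to\cK$. Write $\DD$ for the open unit disc over $\cK$ with coordinate $X$. The letter $A$ denotes a reduced affinoid algebra with a map $\operatorname{Sp}A\to\DD$, for instance a point, endowed with its spectral norm. For a $\Qp$-Banach representation $M$ of $G_L$ put $M_A=M\hot A(\delta)$. If $M$ is $L$-linear, then $M_A=\bigoplus_\tau M_\tau$ with $M_\tau=M\hot_{L,\tau}A(\delta)$. We write $H^i(-)$ for the continuous cohomology of $G_L$, and call a module \emph{acyclic} if $H^0=H^1=0$.

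Since $E(L)[p]=0$, local duality and the Euler characteristic formula show that
\[
\cH=H^1(T\otimes\Lambda(\delta))
\]
is free of rank $2f$ over $\Lambda$. Its formation commutes with base change to $A$ and to the ring of integers of any point of $\DD$ (see \cite[\S1]{Pot}).

\subsection{Period rings}
Let $C=\mathbf C_p$, and let $v$ be the valuation $x\mapsto\ord x^\sharp$ on its tilt $C^\flat$. For $r>0$ put $v_r(\sum p^n[x_n])=\min(n+rv(x_n))$. If $I\subset(0,\infty)$ is a compact interval with rational ends, let $\BB_I$ be the completion of $W(\cO_{C^\flat})[1/p,1/[p^\flat]]$ for $v_I=\min_{r\in I}v_r$. Put $\BB_r=\BB_{[r,r]}$ and $\BB=\varprojlim\BB_I$. Frobenius is an isometry $\vp:\BB_{pI}\to\BB_I$, and Fontaine's map $\theta:\BB_I\to C$ is defined when $1\in I$. Elements on adjacent intervals glue if they agree at the common end.

\begin{theorem}\label{thm:FF}
Let $U=\BB^{\vp^2=-p}$.
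\begin{enumerate}[\upshape(a)]
\item There is a $G_L$-equivariant exact sequence $0\to V\to U\xrightarrow{\theta}C\to0$. Its connecting maps are the Kummer maps of $E$, via the formal logarithm.
\item For $r\le r'$ there is an exact sequence
\[
0\to U\to\BB_{[r,pr']}^2\xrightarrow{\ \mathrm d\ }\BB_{[r,r']}^2\to0,
\]
where $x\in U$ maps to $(x,\vp x)$ and $\mathrm d(x,y)=(\vp x-y,\vp y+px)$.
\item There is $x\in C^\flat$ with $v(x)=1/(q-1)$ such that $t=\sum_{n\in\Z}p^{-n}[x^{q^n}]$ satisfies $g(t)=\kappa(g)t$ for all $g\in G_L$.
\end{enumerate}
\end{theorem}
\begin{proof}
Parts (a) and (c) describe the universal covers of $\hat E$ and of the Lubin--Tate group; see \cite[Chapitre 4]{FF} and \cite[\S\S3--5]{SW}. In (c), the equation $\theta(t)=0$ forces $(q-1)v(x)\in q^\Z$, and we rescale $t$ by a power of $p$. The two-term complex in (b) computes the cohomology of the bundle $\cO(1/2)$ on the Fargues--Fontaine curve, whose $H^1$ vanishes \cite[\S II.2]{FS}.
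\end{proof}

By the theory of the field of norms \cite{Wi}, the tilt of $\widehat L_\infty$ is the completed perfection $k_\infty$ of a $\gamma$-stable field $k_0=\mathbf F_q((z))$ with $v(z)=1$. By class field theory, the upper ramification breaks of $L_\infty/L$ are $1,2,3,\dots$. The first two lower breaks are therefore $1$ and $p+1$, that is,
\begin{equation}\label{eq:breaks}
v(\gamma(z)/z-1)=1,\qquad v(\gamma^p(z)/z-1)=p+1.
\end{equation}
Put $Z=[z]$. The ring $B_I=\BB_I^H$ is the analogue of $\BB_I$ for $k_\infty$ \cite[Chapitre 7]{FF}. As $W(\cO_{k_\infty})$ is the $(p,Z)$-adic completion of $\cO_L[Z^{1/p^\infty}]$, the module $B_{I,\tau}=B_I\hot_{L,\tau}A$ consists of the series
\[
\sum_{i\in\Z[1/p]}a_iZ^i\quad(a_i\in A),\qquad v_r\Bigl(\sum a_iZ^i\Bigr)=\min_i(\ord a_i+ri),
\]
that converge for every $r\in I$.

\begin{theorem}\label{thm:TS}
Let $a>\eps>0$.
\begin{enumerate}[\upshape(a)]
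\item A continuous additive $1$-cocycle $H\to\BB_I\hot A$ with $v_I\ge0$ is the coboundary of an element with $v_I\ge-\eps$. A continuous multiplicative $1$-cocycle $\eta$ with $v_I(\eta-1)\ge a$ is the coboundary of an element $\xi$ with $v_I(\xi-1)\ge a-\eps$. The same holds with $C$ in place of $\BB_I$.
\item If no Hodge--Tate--Sen weight of a character $\psi:G_L\to\cK^\times$ vanishes, then $C\otimes_{\Qp}\cK(\psi)$ is acyclic.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (a) is almost \'etale descent \cite[\S3.2]{Ta}, \cite[\S3.2]{BC}. It applies with any $\eps$ because every finite extension of $k_\infty$ or of $\widehat L_\infty$ contains elements of trace $1$ and valuation greater than $-\eps$. For (b), see \cite{Sen}.
\end{proof}

The weights of $\delta$ are the $\tau(c)\log(1+X)$, so (b) applies at every point of $\DD$ where $\delta$ has infinite order. The unramified character $(1+X)^{\lambda-p^s\lambda_0}$ is the coboundary of a unit of $W(\overline{\mathbf F}_p)[[X]]$. Multiplying by this unit, which preserves every $v_r$, and using (a) and inflation-restriction, we get
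\begin{equation}\label{eq:descent}
H^0(\BB_{I,\tau})=\ker(\partial\,|\,B_{I,\tau}),\qquad H^1(\BB_{I,\tau})=\coker(\partial\,|\,B_{I,\tau}),
\end{equation}
compatibly with restriction to subintervals.

\section{The cohomology of thin annuli}
In this section we find intervals $I$ for which $\partial$ is invertible. Put $\beta=9/20$, and note that $\frac2p+\frac1{p(p-1)}\le\beta$.

\begin{lemma}\label{lem:charp}
The operator $N$ is bijective on $k_\infty/k_0$, and its inverse lowers the quotient valuation by at most $\beta$.
\end{lemma}
\begin{proof}
Let $m\in\Z$ be prime to $p$. We claim that the first exponent prime to $p$ in $N(z^m)$ is the next integer after $m$ that is prime to $p$. If $m\not\equiv-1\pmod p$, this follows from \eqref{eq:breaks}. Next write $N(z^{-1})=a+a'z+\cdots$. If $a'=0$, then $v(N^pz^{-1})\ge p+1$, because $N$ kills constants and raises valuations on $k_0$ by at least $1$. But $N^p=\gamma^p-1$, so $v(N^pz^{-1})=p$ by \eqref{eq:breaks}. Hence $a'\ne0$. Finally,
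\[
N(z^{pn-1})=z^{pn}N(z^{-1})+N(z^n)^p\gamma(z^{-1}),
\]
and the last term has valuation at least $pn+p-1>pn+1$. The claim follows.

Let $k_n=k_0^{1/p^n}$. By the claim, $N$ is bijective on $k_n/k_{n-1}$. Moreover, for $y\in k_n$ there is $x\in k_n$ with
\[
y-Nx\in k_{n-1},\qquad v(x)\ge v(y)-2p^{-n},\qquad v(y-Nx)\ge v(y)-p^{-n}.
\]
Descending to $k_0$, we solve $Nx\equiv y\pmod{k_0}$ with a loss of at most $2/p+\sum_{n\ge2}p^{-n}\le\beta$. Now pass to the completion.
\end{proof}

We say that an operator $\alpha$ has \emph{order} $\ge g(r)$ if $v_r(\alpha x)\ge v_r(x)+g(r)$ for all $x$ and all $r\in I$. Write $B_{I,\tau}=B^0\oplus B^1$ according to whether the exponent of $Z$ is an integer or not, and let $N_{ij}:B^j\to B^i$ be the blocks of $N$.

\begin{lemma}\label{lem:blocks}
The blocks $N_{01}$ and $N_{11}$ have order $\ge0$, the block $N_{10}$ has order $\ge1$, and $N_{00}$ has order $\ge\min(r,1)$. If $\beta r<1$ on $I$, then $N_{11}$ has an inverse of order $\ge-\beta r$.
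\end{lemma}
\begin{proof}
We have $\gamma(Z^i)=Z^i[(\gamma z/z)^i]$. So the matrix of $N$ in the basis $(Z^i)$ has entries in $\cO_L$, never lowers exponents, and reduces modulo $p$ to the matrix of $N$ on $k_\infty$. This gives the first sentence. Let $Q$ be the entrywise Teichm\"uller lift of the inverse in Lemma~\ref{lem:charp}. It has order $\ge-\beta r$, and both $N_{11}Q-1$ and $QN_{11}-1$ have order $\ge1-\beta r>0$.
\end{proof}

Consider the function $\nu=\min(\ord S,1/2)$ on $\DD$. We call $I$ \emph{admissible} for $A$ if
\[
\tfrac{21}{10}\nu<r<\tfrac{22}{10}\nu\qquad\text{for all $r\in I$, at every point of $\operatorname{Sp}A$.}
\]
In that case $\beta r<\nu\le1/2$.

\begin{proposition}\label{prop:outer}
Suppose that $\ord S\le1/2$ at every point of $\operatorname{Sp}A$ and that $I$ is admissible. Then $\partial$ is invertible on $B_{I,\tau}$, with inverse of order $\ge-r$.
\end{proposition}
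\begin{proof}
Since $\beta r<\nu$, the block $N_{11}-S$ has an inverse of order $\ge-\beta r$. The Schur complement is
\[
-S+N_{00}-N_{01}(N_{11}-S)^{-1}N_{10}.
\]
Its last two terms have order $\ge\min(r,1-\beta r)>\max\nu$. It therefore has an inverse of order $\ge-\max\nu$. The formula for the inverse of a block matrix shows that $\partial^{-1}$ has order $\ge-\max\nu-\beta r>-r$.
\end{proof}

Where $\ord S\ge1/2$, admissibility means that $I\subset(\frac{21}{20},\frac{11}{10})$. Here we diagonalize the part of $N$ that competes with $S$.

\begin{lemma}\label{lem:eigen}
Let $I\subset(\frac{21}{20},\frac{11}{10})$. There is $\z\in B_I$ with $v_I(\z/Z-1)>0$ and $\gamma(\z)=\exp(-p/e_0)\z$.
\end{lemma}
\begin{proof}
Let $r\in(\frac{21}{20},\frac{11}{10})$, and let $t$ and $x$ be as in Theorem~\ref{thm:FF}(c). For $0\le j<f$, write $\vp^jt=[x^{p^j}](1+\eps_j)$. The valuations of the terms of $\vp^jt$ are convex in $n$. Comparing $n=\pm1$ with $n=0$ gives
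\[
v_r(\eps_j)\ge\min(rp^j-1,\ 1-rp^{j-f}).
\]
For $j\ge1$ this exceeds $1/(p-1)$. Also $v_r((1+\eps_0)^p-1)\ge\min(r,p(r-1))>1/(p-1)$. Hence $y_j=\log(\vp^jt/t^{p^j})$ is defined for $1\le j<f$, and $v_r(y_j)>1/(p-1)$. If $g\in G_L$ and $a=\log\kappa(g)$, then $g(y_j)=y_j+\sigma^ja-p^ja$.

Put $b_j=\sigma^j(c_0)/e_0\in\cO_L$, so that $\sum_{j=0}^{f-1}p^jb_j=1-q$, and define
\[
\z=t^{q-1}\exp\Bigl(-\sum_{j=1}^{f-1}b_jy_j\Bigr).
\]
Then
\[
g(\z)/\z=\exp\Bigl(-\sum_{j=0}^{f-1}b_j\sigma^ja\Bigr)=\exp(-p\lambda_0(g)/e_0).
\]
In particular $\z$ is fixed by $H$. Since $v_r(\z)=r$ on the whole open interval, the expansion of $\z$ has a single dominant term there, namely a unit of $\cO_L$ times $Z$. We divide by this unit.
\end{proof}

For $k\in\Zp$ put $\mu_{k,\tau}=\exp(-pk/\tau(e_0))-1$, and define the \emph{resonant sets}
\[
\Sigma_\tau=\{X\in\DD: S=\mu_{k,\tau}\text{ for some }k\in\Zp\},\qquad\Sigma=\bigcup_\tau\Sigma_\tau.
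\]
These are compact subsets of a finite extension of $\Qp$, and $\ord S\ge1$ on them.

\begin{proposition}\label{prop:inner}
Suppose that $\ord S\ge1/2$ on $\operatorname{Sp}A$ and that $I$ is admissible. Every $y\in B_{I,\tau}$ can be written uniquely as
\begin{equation}\label{eq:expand}
y=\partial b+\sum_{k\in\Z}y_k\z^k,\qquad b\in B^1,\quad y_k\in A.
\end{equation}
Both $b$ and the sum depend continuously on $y$, and the sum has $v_r=\min(\ord y_k+rk)$. Moreover $\partial\z^k=(\mu_{k,\tau}-S)\z^k$. In particular, $\partial$ is invertible on $B_{I,\tau}$ if $\operatorname{Sp}A$ avoids $\Sigma_\tau$.
\end{proposition}
\begin{proof}
Write $\z^k=x^0_k+x^1_k$ with $x_k^i\in B^i$. We have $v_I(\z^k/Z^k-1)\ge v_I(\z/Z-1)>0$, so the $x^0_k$ form an orthogonal basis of $B^0$ for each $v_r$. The eigenvalue equation gives $x^1_k=-(N_{11}-\mu_{k,\tau})^{-1}N_{10}x^0_k$. Thus the closed span $W$ of the $\z^k$ is the graph of a map $G:B^0\to B^1$ of order $\ge1-\beta r$. On $B_{I,\tau}/W\cong B^1$, the operator $\partial$ acts as $N_{11}-S-GN_{01}$. This is invertible by Lemma~\ref{lem:blocks}, since $\beta r<1/2<1-\beta r$. This proves the assertions about \eqref{eq:expand}. If $\operatorname{Sp}A$ avoids $\Sigma_\tau$, the elements $(\mu_{k,\tau}-S)^{-1}$ are bounded in $A$ because $\Zp$ is compact.
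\end{proof}

\section{Signed lines}
\subsection{Construction and local properties}
The rigid space $\DD\setminus\Sigma$ is an increasing union of closed discs with finitely many open discs removed. It is smooth and connected, so the identity principle holds on it.

\begin{theorem}\label{thm:lines}
Over $\DD\setminus\Sigma$ there is a decomposition $\cH=\bigoplus_\tau(\cL^+_\tau\oplus\cL^-_\tau)$ into rigid analytic line bundles with the following properties.
\begin{enumerate}[\upshape(a)]
\item Let $\chi$ be a point at which $1+S$ has order $p^n>1$. Then
\[
H^1(V\otimes\Qp(\chi))=H^+\oplus H^-,
\]
where $H^\pm$ is a one-dimensional vector space over the field $L\otimes_{\Qp}\Qp(\chi)$ whose $L$-eigenlines, after extension of scalars, are the $\cL^\pm_\tau(\chi)$. The Kummer image $H^1_f$ is $H^+$ if $n$ is odd and $H^-$ if $n$ is even.
\item In a $\Lambda$-basis of $\cH$, the projectors onto the $\cL_\tau^\pm$ are bounded on some annulus $0<\ord X\le\eps$.
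\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Construction.} Let $r\notin p^\Z$, and let $p^m$ be the power of $p$ in $P=[r,pr]$. If $m$ is even, put $\MM^+=\ker(\theta\vp^m:\BB_P\to C)$ and $\MM^-=\BB_P$. If $m$ is odd, interchange the two definitions. For $x\in U$, the condition $(x,\vp x)\in\MM^+\oplus\MM^-$ is equivalent to $\theta(x)=0$. Theorem~\ref{thm:FF} thus gives an exact sequence
\begin{equation}\label{eq:cut}
0\to V\to\MM^+\oplus\MM^-\xrightarrow{\ \mathrm d\ }\BB_r^2\to0.
\end{equation}
Whenever $\BB_{r,A}$ is acyclic, we obtain a decomposition, functorial in $A$,
\begin{equation}\label{eq:decomp}
\cH\otimes A=\bigoplus_\tau\bigl(H^1(\MM^+_\tau)\oplus H^1(\MM^-_\tau)\bigr).
\end{equation}
Cover $\DD\setminus\Sigma$ by the affinoids in $\{\ord S\ge1/2\}\setminus\Sigma$ and by thin affinoids $\{\nu_1\le\ord S\le\nu_2\}$ with $\nu_2\le1/2$. Each has an admissible radius $r\notin p^\Z$, and \eqref{eq:decomp} holds for it by Propositions~\ref{prop:outer} and \ref{prop:inner}.

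Let $r<r'$ both be admissible at a point where $\delta$ has infinite order. Then $[r,r']$ is admissible there too. By Theorems~\ref{thm:FF} and \ref{thm:TS}(b), $H^1(V_A)$ is identified with $H^1(\BB^2_{J,A})$ for each of $J=[r,pr']$, $[r,pr]$ and $[r',pr']$. The restriction maps respect the two coordinates and the $\tau$-components. So $r$ and $r'$ give the same decomposition at this point. Such points are dense, and the decompositions glue to subbundles $\cL^\pm_\tau$.

\emph{Proof of} (a). At $\chi$ we have $\nu=1/(p^{n-1}(p-1))$, so $m=1-n$ for admissible $r$. Put $H^\pm=H^1(\MM^\pm\otimes\Qp(\chi))$. Up to a power of $-p$, the Kummer map on $H^0(C\otimes\Qp(\chi))$ is the connecting map of
\[
0\to\MM^+\oplus\MM^-\to\BB_P^2\to C\to0.
\]
It is therefore an $L$-semilinear injection of an $L\otimes\Qp(\chi)$-line into the space $H^\pm$ of the stated sign. Both parities of $n$ occur, so all $2f$ bundles $\cL_\tau^\pm$ have positive rank. Their ranks add up to $2f$. Hence they are line bundles, and (a) follows.

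\emph{Proof of} (b). The map $(x,y)\mapsto(-\vp y/p,\vp x)$ fixes $U$ and carries \eqref{eq:cut} for $r$ to \eqref{eq:cut} for $r/p$, permuting the summands. Let $r=27/25$, and consider any point with $\ord S=p^{-j}/2$, $j\ge0$. There $rp^{-j}$ is admissible. Up to a permutation, the lines at this point can thus be computed from the fixed sequence \eqref{eq:cut} for $r$. By Proposition~\ref{prop:outer} and Frobenius, $\partial^{-1}$ has order $\ge-2$ on each $B_{r,\tau}$.

Take a cocycle with values in the specialization of $T\otimes\Lambda(\delta)$, and let $x$ be its component in $\MM^\pm_\tau$. By Theorem~\ref{thm:TS}(a) and the bound for $\partial^{-1}$, the cocycle $\mathrm dx$ is the coboundary of an element $y$ of bounded norm. By the open mapping theorem for \eqref{eq:cut}, $y$ has a lift $\tilde y$ of bounded norm. Subtracting the coboundary of $\tilde y$ from $x$, we get a $V_A$-valued cocycle of bounded norm that represents the projected class. None of these bounds depends on $j$ or on the point. Near the boundary of $\DD$ we have $\ord S=p^s\ord X$. So the projectors are uniformly bounded on a sequence of circles tending to the boundary, and the maximum principle gives (b).
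\end{proof}

\subsection{Resonances}\label{S:res}
Assume that $f\ge2$, and fix $\tau$. On the disc $\ord X\ge1$ we use the coordinate $w=\log(1+X)$. In this disc, each $\Sigma_{\tau'}$ is given by $w\in\tau'(e)^{-1}\Zp$. Put $w_k=k/\tau(e)$ for $k\in\Z$.

Suppose that $D$ is a closed subdisc, centred at some $w_k\ne0$, which meets no $\Sigma_{\tau'}$ with $\tau'\neq\tau$. Let $A=\cO(D)$. At the centre, $\partial$ is invertible on $\widehat L_\infty\otimes\cK$ by Theorem~\ref{thm:TS}. After shrinking $D$, we may therefore assume that $C_A$ is acyclic. Put
\[
r=27/25,\qquad P=[r,pr],\qquad P'=[r/p,r],\qquad J=P\cup P',\qquad\Pi=H^1(\BB_{J,\tau}).
\]
On $D\setminus\Sigma_\tau$ the module $\BB_{r,\tau}$ is acyclic, so restriction gives
\[
\Pi=h\oplus h',\qquad h=H^1(\BB_{P,\tau}),\quad h'=H^1(\BB_{P',\tau}).
\]

\begin{lemma}\label{lem:planes}
The $A$-module $\cH\otimes A$ is the direct sum of two copies of $\Pi$ and of line bundles extending the $\cL^\pm_{\tau'}$ for $\tau'\notin\{\tau,\tau\sigma\}$. Over $D\setminus\Sigma_\tau$, the pair $(h,h')$ is $(\cL^+_\tau,\cL^-_{\tau\sigma})$ in one copy and $(\cL^-_\tau,\cL^+_{\tau\sigma})$ in the other. In particular, $\Pi$ is free of rank $2$.
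\end{lemma}
\begin{proof}
Frobenius maps $\BB_{P,\tau\sigma}$ isomorphically onto $\BB_{P',\tau}$. The $\tau$-component of $\mathrm d(x,y)$ is $(\vp x_{\tau\sigma}-y_\tau,\vp y_{\tau\sigma}+px_\tau)$. Its vanishing says that two pairs of elements glue to elements of $\BB_{J,\tau}$. Hence there is an exact sequence
\[
0\to U_A\to\BB_{J,\tau}^2\oplus\bigoplus_{\tau'\notin\{\tau,\tau\sigma\}}\BB_{P,\tau'}^2\to\bigoplus_{\tau'\ne\tau}\BB_{r,\tau'}^2\to0.
\]
The last term is acyclic by Proposition~\ref{prop:inner}, and $H^1(U_A)=\cH\otimes A$.
\end{proof}

Fix a basis of $\Pi$, and let $\pi(w)$ be the matrix of the projector onto $h$ along $h'$.

\begin{proposition}\label{prop:Borel}
On $D\setminus\Sigma_\tau$ we have
\[
\pi(w)=\pi_0(w)+\sum_{k\in\Z,\ w_k\in D}\frac{R_k}{w-w_k},
\]
where $\pi_0\in M_2(A)$, the constant matrices $R_k$ tend to $0$ exponentially as $k\to\pm\infty$, and every $R_k$ is non-zero.
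\end{proposition}
\begin{proof}
By \eqref{eq:descent}, $\Pi=B_{J,\tau}/\partial B_{J,\tau}$. The class map $y\mapsto[y]\in\Pi\cong A^2$ is continuous by the open mapping theorem. Write $\xi\in B_{r,\tau}$ as $\xi_P-\xi_{P'}$, where $\xi_P$ collects the terms with exponent $i\ge0$. Then $\xi_P\in B_{P,\tau}$ and $\xi_{P'}\in B_{P',\tau}$. The formula
\[
\fc(\xi)=\partial(\xi_P)-(\partial\xi)_P=\partial(\xi_{P'})-(\partial\xi)_{P'}
\]
therefore defines a continuous $A$-linear map $\fc:B_{r,\tau}\to B_{J,\tau}$.

Let $y\in B_{J,\tau}$. At a point $w\notin\Sigma_\tau$, let $\xi\in B_{r,\tau}$ solve $\partial\xi=y$. The element $y-y_P-\fc(\xi)$ of $B_{J,\tau}$ equals $y-\partial(\xi_P)$ on $P$ and $-\partial(\xi_{P'})$ on $P'$. So its class is $\pi[y]$. In terms of \eqref{eq:expand},
\begin{equation}\label{eq:pi}
\pi[y]=[y-y_P-\fc(b)]-\sum_{k\in\Z}\frac{[\fc(y_k\z^k)]}{\mu_{k,\tau}-S}.
\end{equation}
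The expansion \eqref{eq:expand} holds on an admissible interval $[r-a,r+a]$ with $a>0$. Hence $v_r(y_k\z^k)\ge a|k|-O(1)$, and the numerators decay exponentially in $A^2$. If $w_k\notin D$, the denominator is a unit of $A$ with uniformly bounded inverse. If $w_k\in D$, it is $p^s(w-w_k)$ times a unit of norm $1$. Apply \eqref{eq:pi} to representatives of the basis of $\Pi$, and subtract from each term its polar part. This gives the expansion and the decay.

Now specialize at $w=w_k$. Up to a non-zero scalar, $R_k$ sends $[y]$ to $y_k\,[\fc(\z^k)]$. The functional $y\mapsto y_k$ is continuous on $B_{r,\tau}$, kills the image of $\partial$, and takes the value $1$ on $\z^k$. As $B_{J,\tau}$ is dense in $B_{r,\tau}$, it is non-zero on $\Pi$.

It remains to show that $[\fc(\z^k)]\ne0$. Suppose that $\fc(\z^k)=\partial x$ with $x\in B_{J,\tau}$. Since $\partial\z^k=0$, both $(\z^k)_P-x$ and $(\z^k)_{P'}-x$ are killed by $\partial$. But $B_{P,\tau}$ injects into $B_{pr,\tau}$, and $B_{P',\tau}$ injects into $B_{r/p,\tau}$. The modules $\BB_{pr,\tau}\cong\BB_{r,\tau\sigma^{-1}}$ and $\BB_{r/p,\tau}\cong\BB_{r,\tau\sigma}$ are acyclic at $w_k$, because $\tau\sigma^{\pm1}\ne\tau$. Both elements therefore vanish. So does their difference $\z^k$, which is absurd.
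\end{proof}

\begin{lemma}\label{lem:nomobius}
There is no $g\in M_2(A)$ with $\det g\ne0$ such that $gh\subset h'$ on $D\setminus\Sigma_\tau$.
\end{lemma}
\begin{proof}
Such a $g$ would give three identities:
\begin{equation}\label{eq:three}
\operatorname{tr}\pi=1,\qquad\det\pi=0,\qquad\operatorname{tr}(g\pi)=0.
\end{equation}
Choose a subdisc of $D$, centred at one of the $w_k$, on which $|\det g|$ is a non-zero constant. It contains $w_k$ for infinitely many $k$, and we consider only these $k$.

Fix a unit $u\in\overline\Q_p$ whose residue is not in $\mathbf F_p$, and let $x=p^mu/\tau(e)$ with $m\to\infty$. Then $w_k+x\notin\Sigma_\tau$ and $|w_k+x-w_l|\ge|w_k-w_l|$ for all $l$. For $l\neq k$, the quantity $|w_k-w_l|^{-1}$ is at most a constant times the ordinary absolute value of $k-l$. By Proposition~\ref{prop:Borel},
\[
\pi(w_k+x)=R_kx^{-1}+Q+Q'x+O_k(x^2),\qquad Q'=\pi_0'(w_k)-\sum_{l\ne k}\frac{R_l}{(w_k-w_l)^2},
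\]
and $\|Q'\|=O(k^2)$. We compare coefficients in \eqref{eq:three}.

First, $R_k$ is nilpotent. After a change of basis in $\mathrm{GL}_2(\cO_\cK)$, it equals $\left(\begin{smallmatrix}0&\varrho\\0&0\end{smallmatrix}\right)$ with $\varrho\ne0$. Write $g_{ij}$ and $g'_{ij}$ for the entries of $g$ and of its derivative at $w_k$, in this basis. The coefficients of $x^{-1}$ give $Q_{21}=g_{21}=0$. Thus $|g_{11}g_{22}|=|\det g|$, so $|g_{11}|$ and $|g_{22}|$ are bounded above and below independently of $k$. The constant coefficients give
\[
Q_{11}+Q_{22}=1,\qquad Q_{11}Q_{22}=\varrho Q'_{21},\qquad g_{11}Q_{11}+g_{22}Q_{22}=-\varrho g'_{21}.
\]
As $k\to\infty$, the last two right-hand sides tend to $0$, because $\varrho$ decays exponentially. By the first two equations, one of $Q_{11},Q_{22}$ is then close to $0$ and the other is close to $1$. This contradicts the third equation.
\end{proof}

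\begin{corollary}\label{cor:free}
After interchanging the names of $h$ and $h'$ if necessary, the following holds. Every $A$-bilinear form $b$ on $\Pi$ that vanishes on $h\times h'$ over $D\setminus\Sigma_\tau$ also vanishes on $\Pi\times h'$ there.
\end{corollary}
\begin{proof}
If both $h$ and $h'$ were defined over $\operatorname{Frac}A$, then $\pi$ would be meromorphic on the closed disc $D$. This is impossible, since the expansion in the previous proof shows that $\pi$ is unbounded near each $w_k$. Say that $h$ is not defined over $\operatorname{Frac}A$.

Let $b\ne0$ vanish on $h\times h'$, and write $b(x,x')=\det(gx,x')$. By Lemma~\ref{lem:nomobius}, $\det g=0$. So $b=\alpha\otimes\alpha'$ for non-zero $A$-linear forms $\alpha,\alpha'$. By the identity principle, $\alpha(h)=0$ or $\alpha'(h')=0$ on all of $D\setminus\Sigma_\tau$. The first possibility is excluded by the choice of $h$.
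\end{proof}

\section{The case of a $\Zp$-extension}
Let $F_\infty/F$ satisfy \textbf{(H.gen)}, with distinguished exponent $\tau(e_\p)$. Then $[F_\p:\Qp]\ge2$, and $\p$ ramifies in $F_\infty$. Let $\mathfrak G$ be the Galois group of the maximal extension of $F$ unramified outside $p$, infinity and the bad primes of $E$. We now write
\[
\cH=\bigoplus_{\q\mid p}H^1(F_\q,T\otimes\Lambda(\delta)).
\]
Theorem~\ref{thm:lines} gives lines $\cL^\pm_{\q,\tau'}$ for each $\q$ that ramifies in $F_\infty$. They are all defined on the complement $\Omega\subset\DD$ of the resonant sets, which is connected.

Choose a sign for each ramified $\q$, and let $\cB$ be the sum of all the lines with the chosen signs. An \emph{exchange} of $\cB$ is a bundle $\cB'$ obtained by removing one line at $\p$ and adding one line at $\p$ of the opposite sign. For a submodule $\cG\subset\cH$ and $x\in\Omega$, let $\cG(x)$ be the span of its image in the fibre at $x$. We write $\rk(\cG+\cB)$ for the maximum of $\dim(\cG(x)+\cB(x))$ on $\Omega$.

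\begin{proposition}\label{prop:exchange}
For every $\Lambda$-submodule $\cG\subset\cH$ there is an exchange $\cB'$ of $\cB$ such that $\rk(\cG+\cB')\le\rk(\cG+\cB)$.
\end{proposition}
\begin{proof}
Take $k\ne0$ divisible by a high power of $p$. By \textbf{(H.gen)}, the point $w=k/\tau(e_\p)$ lies in the resonant set of $(\p,\tau)$ and in no other. Let $D$ be a small disc around it as in \S\ref{S:res}, avoiding all the other resonant sets. By Lemma~\ref{lem:planes}, $\cB$ is the sum of $h$ in one copy of $\Pi$, of $h'$ in the other copy, and of lines that are analytic on all of $D$.

Form the matrix whose columns are generators of $\cG$ and of these remaining lines, together with variable vectors $x$ and $x'$ in the two copies of $\Pi$. Its minors of size $\rk(\cG+\cB)+1$ vanish for $(x,x')\in h\times h'$. Each minor becomes an $A$-bilinear form when multiplied by arbitrary linear forms in those of $x,x'$ that it does not involve. By Corollary~\ref{cor:free}, the minors still vanish when $x$ is arbitrary and $x'\in h'$. Taking $x\in h'$ amounts to an exchange $\cB'$. The required bound thus holds on $D\setminus\Sigma_\tau$, and hence on $\Omega$ by the identity principle.
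\end{proof}

Let $\chi$ be a character of $\mathfrak G$ of order $p^n$, cutting out the field $F_\chi$. We say that $\chi$ \emph{occurs in $E$} if it occurs in $E(F_\chi)\otimes\overline\Q_p$. Let $G_\chi$ be the image of $H^1(\mathfrak G,V(\chi))$ in $\bigoplus_{\q\mid p}H^1(F_\q,V(\chi))$, and let $B_\chi$ be the sum of the Kummer images.

\begin{lemma}\label{lem:points}
Suppose that $\chi$ occurs in $E$, and that $H^1(F_\p,V(\chi))$ is decomposed as in Theorem~\ref{thm:lines}\textup{(a)}. Then every exchange $B'$ of $B_\chi$ satisfies
\[
\dim(G_\chi+B')=\dim(G_\chi+B_\chi)+1.
\]
\end{lemma}
\begin{proof}
There is a point of infinite order in $E(F_\chi)$ that is killed by the $p^n$th cyclotomic polynomial in a generator of $\Gal(F_\chi/F)$. Its logarithm in $F_\chi\otimes_FF_\p$ is non-zero. The cyclotomic polynomial is irreducible over $\Qp$, so this logarithm has a non-zero component at every faithful character of $\Gal(F_\chi/F)$. We thus obtain Kummer classes
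\[
u\in H^1(\mathfrak G,V(\chi)),\qquad u'\in H^1(\mathfrak G,V(\chi^{-1})),
\]
which are defined over $\Qp(\chi)$ and non-zero at $\p$.

The localization of $u$ lies in $G_\chi\cap B_\chi$. At $\p$ it is a non-zero vector of a line over the field $F_\p\otimes\Qp(\chi)$, so its component in every eigenline is non-zero. Removing one eigenline from $B_\chi$ therefore does not change $G_\chi+B_\chi$.

Consider the sum over $\q\mid p$ of the local Tate pairings with $u'$. This functional kills $B_\chi$, because the Kummer images are mutually orthogonal. It kills $G_\chi$ by global reciprocity, because $u'$ is locally trivial away from $p$. It is non-zero on $H^1(F_\p,V(\chi))$, and hence on the summand $H^\pm$ opposite to the Kummer image. Being defined over $\Qp(\chi)$, it is non-zero on each of the Galois conjugate eigenlines of that summand. None of these lines is therefore contained in $G_\chi+B_\chi$.
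\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F_n$ be the $n$th layer of $F_\infty$. Let $\cG\subset\cH$ be generated by the image of $H^1(\mathfrak G,T\otimes\Lambda(\delta))$ and by the modules $\varprojlim\hat E(F_n\otimes F_\q)$, for the primes $\q\mid p$ that are unramified in $F_\infty$. Norms on a formal group are surjective in unramified extensions, so the latter modules specialize onto the Kummer images. As $H^2(\mathfrak G,T\otimes\Lambda(\delta))$ is finitely generated over $\Lambda$, the global $H^1$ specializes to a spanning set of $H^1(\mathfrak G,V(\chi))$ for all but finitely many $\chi$. By Theorem~\ref{thm:lines}(a), for $\chi$ of large order we thus have
\[
\cG(\chi)+\cB(\chi)=G_\chi+B_\chi
\]
for one of the finitely many choices of $\cB$, and likewise for all exchanges.

Fix $\cB$. Consider the matrix made of generators of $\cG$ and the columns of the projector onto $\cB$, and choose a non-zero minor of size $\rk(\cG+\cB)$. By the identity principle and Theorem~\ref{thm:lines}(b), it is a non-zero bounded analytic function on an annulus $0<\ord X\le\eps$. Its Laurent coefficients lie in the discretely valued field $\cK$, so a single term dominates when $\ord X$ is small. Hence $\dim(\cG(\chi)+\cB(\chi))=\rk(\cG+\cB)$ for all $\chi$ of large order. For such $\chi$, Proposition~\ref{prop:exchange} and Lemma~\ref{lem:points} show that $\chi$ does not occur in $E$. So $\rank E(F_n)$ is bounded.

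The group $E(F_\infty)$ has no $p$-torsion, since $E(F_\p)[p]=0$ and $F_\infty/F$ is pro-$p$. Its remaining torsion injects into the reduction at a prime above $\p$, whose residue field is finite. Let $m$ be the order of the torsion subgroup, and let the rank be maximal over $F_n$. For $P\in E(F_\infty)$ and $g\in\Gal(F_\infty/F_n)$, the point $gP-P$ is torsion. Thus $mE(F_\infty)\subset E(F_n)$, and $E(F_\infty)$ is finitely generated.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $f=[F:\Q]$. The map $\lambda\mapsto c$ embeds $\Hom(G_F,\Qp)$ in $F_p$, and $e=(1-p\sigma)^{-1}c$. So \textbf{(H.gen)} fails exactly when
\begin{equation}\label{eq:degenerate}
\sigma^jc=\zeta c\qquad\text{for some $0<j<f$ and some $\zeta\in\mu_{p-1}$.}
\end{equation}

(a) Each of these finitely many eigenspaces has dimension at most $\gcd(j,f)\le f/2$. By class field theory, $\dim\Hom(G_F,\Qp)\ge f/2+1$.

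(b) Since $f$ is prime, \eqref{eq:degenerate} implies that $\sigma c=\zeta c$ for some $\zeta\in\mu_{p-1}$. Let $u$ be a unit of $F$ of infinite order. Reciprocity gives $\Tr(c\log u)=0$, that is, $\sum_j\zeta^j\log\sigma^ju=0$. The $\Q$-linear relations among the $\log\sigma^ju$ form a proper subspace of $\Q^f$ that is stable under cyclic shifts and contains $(1,\dots,1)$. As $f$ is prime, this vector spans it. By Brumer's theorem \cite{Br}, $\Q$-linearly independent $p$-adic logarithms of algebraic numbers are linearly independent over $\overline\Q$. Hence $\zeta=1$. So $c\in\Qp$, and $F_\infty$ is cyclotomic.

(c) Leopoldt's conjecture holds for abelian fields \cite{Br}, and complex conjugation is $\sigma^{f/2}$. So $c=a+b$ with $a\in\Qp$ and $\sigma^{f/2}b=-b$, and $a\ne0$ by hypothesis. If \eqref{eq:degenerate} holds, taking traces gives $\zeta=1$. Every non-trivial subgroup of $\Gal(F/\Q)$ contains $\sigma^{f/2}$, so $b=0$ and $F_\infty$ is cyclotomic. That case is the theorem of Kato and Rohrlich \cite[Theorem 14.4]{Ka}.
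\end{proof}

\section{The case of a $\Zp^d$-extension}
We keep the hypotheses of Theorem~\ref{thm:multi}. By Theorem~\ref{thm:main}, we may assume that $d\ge2$. Let $L=F_p$, and let $\lambda_1,\dots,\lambda_d$ be any basis of $\Hom(\Gal(\widetilde F/F),\Zp)$. Put
\[
\Lambda_d=\Zp[[X_1,\dots,X_d]],\qquad\delta=\prod_i(1+X_i)^{\lambda_i},\qquad\cH=H^1(L,T\otimes\Lambda_d(\delta)).
\]
As $p$ is inert, $\lambda_1$ is ramified at $p$. We use the notation $s,S,\nu$ attached to $\lambda_1$ and $X_1$. For a power $M$ of $p$ and a small $\eps>0$, define the cone
\[
\cY_M=\{0<\ord X_1\le\eps,\quad\ord X_i\ge M\ord X_1\text{ for }i\ge2\}.
\]
It is the product of an annulus and of the closed unit polydisc in the variables $Y_i=X_i/X_1^M$. If
\begin{equation}\label{eq:near}
\lambda=\lambda_1+a_2\lambda_2+\dots+a_d\lambda_d,\qquad a_i\in M\Zp,
\end{equation}
and $M\eps\le1$, then the curve $\{(1+X)^\lambda:0<\ord X\le\eps\}$ lies in $\cY_M$.

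\begin{lemma}\label{lem:cone}
Let $M\ge4p^s$, and let $\eps$ be small. Over $\cY_M$, the module $\cH$ splits into lines $\cL^\pm_\tau$ with bounded projectors, and Theorem~\ref{thm:lines}\textup{(a)} holds at all points of finite order. On the curves \eqref{eq:near}, these are the lines attached to $\lambda$.
\end{lemma}
\begin{proof}
Let $I$ be admissible for an affinoid or a point of $\cY_M$, on which $\nu$ has minimum $\nu_0$. There $\eta=\prod_{i\ge2}(1+X_i)^{\lambda_i}$ satisfies $\ord(\eta-1)\ge4\nu_0$. By Theorem~\ref{thm:TS}(a), $\eta|_H$ is trivialized by an element $\xi$ with $v_I(\xi-1)\ge3\nu_0$. Thus \eqref{eq:descent} holds with $\partial$ replaced by $\partial+(u-1)\gamma$, where $u=\eta(\gamma)\gamma(\xi)/\xi$ for a lift of $\gamma$ to $G_L$. We have $v_I(u-1)\ge3\nu_0>r$ for $r\in I$. So Proposition~\ref{prop:outer} remains valid for this operator, with the same bound.

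The proof of Theorem~\ref{thm:lines} now applies. For the gluing we use the dense set of points at which no Hodge--Tate--Sen weight vanishes. For the boundedness we apply the maximum principle in $X_1$ with the $Y_i$ fixed. Finally, each $\lambda$ in \eqref{eq:near} has the same $s$ as $\lambda_1$, and hence the same admissible radii. This gives the last assertion, since \eqref{eq:decomp} depends only on $\delta$ and $r$.
\end{proof}

\begin{lemma}\label{lem:count}
Let $\Delta\ne0$ be a bounded analytic function on $\cY_M$, defined over $\cK$. There is $M'\ge M$ such that $\Delta$ vanishes at only $O(p^{(d-1)n})$ characters of order $p^n$ in $\cY_{M'}$.
\end{lemma}
\begin{proof}
Write $\Delta=\sum a_{i,j}X_1^iY^j$, and scale it so that $\min\ord a_{i,j}=0$. Its reduction is a non-zero power series in $X_2,\dots,X_d$ over a field of Laurent series in $X_1$. For $2\le i<d$, the elements $1+X_i-(1+X_d)^a$, $a\in\Zp$, are pairwise non-associate primes. Eliminating one variable at a time, we find a subgroup $\{1+X_i=(1+X_d)^{a_i}\}$ on which the reduction is non-zero. Changing the basis of $\Zp\lambda_2+\dots+\Zp\lambda_d$ does not change the cones. So we may assume that for some $l$, the coefficient $\Delta_l(X_1)$ of the monomial $Y_d^l$ has non-zero reduction.

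Let $t=\ord X_1$ be small. There is then a constant $c_1>0$ such that
\[
\ord\Delta_l(X_1)\le c_1t,\qquad\ord a_{i,j}+it\ge-c_1t\quad\text{for all }i,j.
\]
The first inequality holds because a term with unit coefficient dominates $\Delta_l$. The second follows by linear interpolation between $t=0$ and $t=\eps$.

Take $M'>M+2c_1$, and fix the first $d-1$ coordinates of a point of $\cY_{M'}$. Then $\Delta=\sum b_mY_d^m$, where $\ord b_l\le c_1t$ and $\ord b_m\ge-c_1t$ for all $m$. This series has at most $l$ zeros with $\ord Y_d\ge(M'-M)t$. For characters of order $p^n$, there are at most $p^{(d-1)n}$ choices of the first $d-1$ coordinates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
The cohomology of $\mathfrak G$ with coefficients in $T\otimes\Lambda_d(\delta)$, and in all its specializations, is computed by a bounded complex of finite free $\Lambda_d$-modules \cite[\S1]{Pot}. So the multiplicities of characters in the groups $E(\widetilde F_n)$ are bounded. Also, $H^1$ commutes with specialization outside the zeros of some non-zero $\Delta_0\in\Lambda_d$. Let $\cG\subset\cH$ be the image of the global $H^1$.

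Fix a cone as in Lemma~\ref{lem:cone}. For every sum $\cB$ of some of the lines $\cL^\pm_\tau$, choose a non-zero minor that computes the generic rank of $\cG+\cB$. Let $\Delta$ be the product of these minors and $\Delta_0$. It is bounded and non-zero. Let $M'$ be given by Lemma~\ref{lem:count}.

By \eqref{eq:degenerate} and the hypothesis on $\widetilde F$, condition \textbf{(H.gen)} holds outside finitely many proper subspaces of $\Hom(\Gal(\widetilde F/F),\Qp)$. So it holds for all $\lambda$ in \eqref{eq:near} with $(a_i)$ in some ball of $(M'\Zp)^{d-1}$. The corresponding curves carry at least a constant times $p^{dn}$ characters of order $p^n$. By Lemma~\ref{lem:count}, one of these curves is not contained in $\{\Delta=0\}$. On that curve, all the sums $\cG+\cB$ have the same generic rank as on the cone. Proposition~\ref{prop:exchange}, applied to the specialization of $\cG$, now provides for each sign an exchange that does not increase the generic rank on the cone. By Lemma~\ref{lem:points}, every character in the cone that occurs in $E$ is a zero of $\Delta$. So $\cY_{M'}$ contains only $O(p^{(d-1)n})$ such characters of order $p^n$.

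Every character of order $p^n$ has the form $\zeta^\lambda$, with $\zeta$ of order $p^n$ and $\lambda$ surjective. For large $n$, it lies in $\cY_{M'}$ whenever $\lambda$ lies in the open neighbourhood $\Zp^\times(\lambda_1+\sum_{i\ge2}M'\Zp\lambda_i)$ of $\lambda_1$. The surjective homomorphisms form a compact set, and $\lambda_1$ was an arbitrary one. Finitely many cones therefore contain all characters of large order. Summing over the orders $p^m\le p^n$ gives $\rank E(\widetilde F_n)=O(p^{(d-1)n})$. The last assertion of the theorem follows from the proof of Corollary~\ref{cor:main}(a).
\end{proof}

\end{document}
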